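\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\red}{red}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Joint Equidistribution of Horocycles and CM Points]{Joint Equidistribution of Non-Archimedean Horocycles and CM Points}
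\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Ratner's equidistribution theorem, with a power saving, for diagonal horocycles in a product of $r$ compact quaternionic quotients of $\SL_2(k)$. Here $k$ is $\Q_p$ or a local function field, of odd residue characteristic. The exponent is explicit and depends only on $r$. As an application, we obtain the mixing conjecture of Michel and Venkatesh for Gross points of conductor $p^n$, $n\to\infty$, with a power saving and for any number of shifts. This gives a power saving in the theorem of Cornut and Vatsal on simultaneous supersingular reductions of Heegner points. The proof uses no projection theorem and no sum-product estimate.
\end{abstract}

\maketitle

\section{Introduction}

Let $Z$ be either $\Z$ or the polynomial ring $\F[T]$ over a finite field, and let $F$ be its field of fractions. We write $\|\cdot\|$ for the absolute value at infinity, so that $\|e\|=\#(Z/eZ)$ for $0\ne e\in Z$. Fix a prime element $\varpi$ for which $p=\|\varpi\|$ is odd, and let $k$ and $\oo$ be the completions of $F$ and $Z$ at $\varpi$. We set
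\[
\pi=\varpi^2,\qquad q=p^2,\qquad G=\SL_2(k),\qquad U_m=\{g\in\SL_2(\oo)\mid g\equiv 1 \bmod \pi^m\},
\]
\[
u(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad d=\begin{pmatrix}\varpi&0\\0&\varpi^{-1}\end{pmatrix},\qquad g_{a,n}=u(a)d^n.
\]
A \emph{definite order} will mean a subring $R\subset M_2(\oo)$, with $R\otimes\oo=M_2(\oo)$, that is a $Z$-order in a quaternion algebra over $F$ ramified at infinity. Then $\Gamma=G\cap R[1/\varpi]$ is a cocompact lattice, and we give $X=\Gamma\backslash G$ its invariant probability measure. Take $r$ such spaces $X_1,\dots,X_r$, a point $\bx=(x_1,\dots,x_r)$ of their product, and functions $\phi_i$ on $X_i$. Our aim is to bound
\begin{equation}\label{def-E}
\mathcal{E}_n=\int_{\oo}\prod_{i=1}^r\phi_i(x_ig_{a,n})\,da-\prod_{i=1}^r\int_{X_i}\phi_i ,
\end{equation}
where $\oo$ has measure 1.

For $r=1$, a power saving follows from mixing. For $r\ge2$, the group $\{u(a)\}$ is no longer horospherical in $G^r$, and the problem belongs to the theory of unipotent rigidity. Table \ref{table0} lists earlier results on products of $\SL_2$, most of which also cover other quotients.

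\begin{table}[htbp]
\centering\small
\begin{tabular}{|l||c|c|c|c|}
\hline
 & Local fields & $r$ & Conclusion & Rate\\ \hline
Margulis--Tomanov \cite{MT} (1994) & char.\ $0$ & any & invariant measures & none\\ \hline
Ratner \cite{Ra95} (1995) & char.\ $0$ & any & equidistribution & none\\ \hline
Einsiedler--Mohammadi \cite{EM} (2012) & char.\ $>0$ & 2 & joinings & none\\ \hline
Lindenstrauss--Mohammadi \cite{LM} (2023) & $\mathbb{R}$ & 2 & density & power\\ \hline
Lin \cite{Li} (2024) & $\Q_p$ & 2 & density & power\\ \hline
Lindenstrauss--Mohammadi--Wang \cite{LMW} (2025) & $\mathbb{R}$ & 2 & equidistribution & power\\ \hline
Lindenstrauss--Mohammadi--Yang \cite{LMY} (2026) & char.\ $0$ & any & equidistribution & power\\ \hline
Theorem \ref{main-thm} & $\Q_p$, char.\ $>0$ & any & equidistribution & explicit power\\ \hline
\end{tabular}
\caption{Diagonal horocycles in products of $r$ factors}\label{table0}
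\end{table}

The closest work is \cite{LMY}, which outlines a proof of a polynomial rate for arithmetic quotients over number fields by means of projection theorems. For a fixed prime and fixed orders over $\Z$, we therefore do not claim the existence of \emph{some} power saving as new. Theorem \ref{main-thm} goes further in two ways. It holds in positive characteristic, where to our knowledge no rate was known even for $r=2$. It is also explicit and uniform in the field $k$ and in the orders. In particular, it applies when $n$ is fixed and $p\to\infty$.

To state it, we need to describe the obstruction to equidistribution. For $x=\Gamma g\in X$, put $R_x=M_2(\oo)\cap g^{-1}R[1/\varpi]g$. This is a definite order, and the stabiliser of $x$ is $G\cap R_x[1/\varpi]$. The \emph{length} of $\alpha\in FR_x$ is $\|\alpha\|=\|\det\alpha\|^{1/2}$. We say that $X$ has \emph{size at most $M$} if, for every $x\in X$, we have $\vol(xU_0)\ge M^{-2}$ and $R_x$ contains four linearly independent elements of length at most $M$. Such an $M$ exists because $X/U_0$ is finite. For an Eichler order over $\Z$, the reduced discriminant will do (Lemma \ref{size}).

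A \emph{link} from $x\in X$ to $x'\in X'$ is an element $h\in\PGL_2(k)$ such that
\[
e\,hR_x[1/\varpi]h^{-1}\subset R_{x'}[1/\varpi]\qquad\text{for some } 0\ne e\in Z.
\]
Its \emph{height} is the least possible $\|e\|$. The \emph{level} of $h$ is the largest $m\ge1$ such that $h$ has a representative congruent to $1$ modulo $\pi^m$. It is $0$ if there is no such $m$, and $\infty$ if $h=1$. A link of small height and large level means that $(x,x')$ is close to a Hecke correspondence of small degree. We let $\lambda_\tau(\bx)$ be the supremum of the levels of all links of height at most $q^\tau$ from $x_i$ to $x_j$, $i<j$, and we set $\lambda_\tau(\bx)=0$ if there are none.

\begin{theorem}\label{main-thm}
Let $r\ge1$ and $A=(100r)^{5r}$. Suppose that $X_1,\dots,X_r$ have size at most $M$, and let $t,n$ be positive integers satisfying
\[
q^t>2M\qquad\text{and}\qquad n\ge At+\lambda_{At}(\bx).
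\]
Then for all $U_t$-invariant functions $\phi_i$ with $|\phi_i|\le1$, we have $|\mathcal{E}_n|\le q^{-t}$.
\end{theorem}

The term $\lambda_{At}(\bx)$ cannot be omitted: if $x_2\in x_1U_{n+t}$, then $x_2g_{a,n}\in x_1g_{a,n}U_t$ for every $a\in\oo$. Since $d^{-n}g_{a,n}=u(\pi^{-n}a)$, the theorem has the following consequence for unipotent orbits.

\begin{corollary}\label{cor-unip}
With the same notation, suppose that $q^t>2M$ and $n\ge At+\lambda_{At}(\bx d^{-n})$. Then
\[
\left|q^{-n}\int_{\pi^{-n}\oo}\prod_{i=1}^r\phi_i(x_iu(b))\,db-\prod_{i=1}^r\int_{X_i}\phi_i\right|\le q^{-t}.
\]
\end{corollary}

Now take $Z=\Z$ and $\varpi=p$. Let $K$ be an imaginary quadratic field of discriminant $D$ with $p\nmid D$, and let $\OO_n=\Z+p^n\OO_K$. Let $R\supset\OO_K$ be an Eichler order, of discriminant prime to $p$, in a definite quaternion algebra $B$. We identify $R\otimes\Z_p$ with $M_2(\Z_p)$ so that $\sqrt D=\left(\begin{smallmatrix}0&1\\D&0\end{smallmatrix}\right)$. The class set $\Cl(R)=B^\times\backslash\widehat B^\times/\widehat R^\times$ carries the probability measure $\omega$ that weights a class inversely to the number of units of the associated order. The \emph{Gross points} of conductor $p^n$ are
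\[
z_R(\sigma)=[\sigma\diag(p^n,1)]\in\Cl(R),\qquad \sigma\in\Pic(\OO_n)=K^\times\backslash\widehat K^\times/\widehat\OO_n^\times .
\]
Let $\mathrm{N}(\tau)$ be the least norm of an integral ideal in the class $\tau\in\Pic(\OO_n)$.

The mixing conjecture of Michel and Venkatesh \cite{MV} predicts that a packet of CM points and its shift by $\tau$ become independent when $\mathrm{N}(\tau)\to\infty$. Shifts of small norm were treated in \cite{ElMV}. The general results of Khayutin \cite{Kh} (under hypotheses on split primes and exceptional zeros) and of Blomer, Brumley and Khayutin \cite{BBK} (under GRH) concern varying fields $K$ and give no power saving. The next theorem deals with the complementary case of a growing conductor.

\begin{theorem}\label{thm-mix}
Let $R_1,\dots,R_r$ be Eichler orders as above, of reduced discriminant at most $M$. Suppose that any two of them either coincide, together with their embeddings, or lie in non-isomorphic algebras. Let $\tau_1,\dots,\tau_r\in\Pic(\OO_n)$, and let $\mathcal{N}$ be the minimum of $p^n$ and the numbers $\mathrm{N}(\tau_i\tau_j^{-1})$ with $i\ne j$ and $R_i=R_j$. Then for any $c_i\in\Cl(R_i)$,
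\[
\left|\frac{\#\{\sigma\mid z_{R_i}(\sigma\tau_i)=c_i\text{ for all }i\}}{\#\Pic(\OO_n)}-\prod_{i=1}^r\omega(c_i)\right|\le 2p^2M|D|\,\mathcal{N}^{-1/(8A)},
\]
where $A=(100r)^{5r}$.
\end{theorem}

Let $N$ be prime to $p$, with all its prime factors split in $K$. Fix an ideal $\mathfrak n$ with $\OO_K/\mathfrak n\cong\Z/N\Z$, and let $P_n\in X_0(N)$ be the Heegner point $\mathbb{C}/\OO_n\to\mathbb{C}/(\mathfrak n\cap\OO_n)^{-1}$. Let $\Delta$ be the torsion subgroup of $\mathcal{G}=\varprojlim\Pic(\OO_n)$, and let $\Delta_0\subset\Delta$ be generated by the ramified primes. For a prime $\ell\ne p$ inert in $K$, let $\red_\ell$ denote reduction at a fixed place above $\ell$. We weight the supersingular points of $X_0(N)$ in characteristic $\ell$ inversely to their numbers of automorphisms, and again call this probability measure $\omega$.

\begin{corollary}\label{cor-CV}
Let $S$ be a finite set of primes $\ell\ne p$ inert in $K$. Let $\mathcal{T}\subset\Delta$ consist of elements that are distinct modulo $\Delta_0$ and satisfy $\tau^m=1$, and put $r=\#S\cdot\#\mathcal{T}$. For any supersingular points $c_{\ell,\tau}$ in characteristic $\ell$, the proportion of $\sigma\in\Pic(\OO_n)$ such that
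\[
\red_\ell(P_n^{\sigma\tau})=c_{\ell,\tau}\qquad\text{for all }\ell\in S,\ \tau\in\mathcal{T}
\]
differs from $\prod\omega(c_{\ell,\tau})$ by at most $2p^2N|D|(\max S)\,p^{-n/(8Am)}$.
\end{corollary}

Without a rate, this is the theorem of Vatsal and Cornut \cite{Va,Co,CV} that underlies their proofs of Mazur's conjecture. They deduced it from \cite{Ra95}. Jetchev and Kane \cite{JK} obtained effective results for a single reduction map.

The proof of Theorem \ref{main-thm} is an induction on $r$. Several of its ingredients are familiar. The drift of nearby horocycles goes back to Ratner \cite{Ra83}, and the combination of the Cauchy--Schwarz inequality with mixing is modelled on Venkatesh \cite{Ve}. Lemma \ref{closing} is a closing lemma in the manner of \cite{EiMV,LM}, and Lemma \ref{avoid} is a form of the linearisation of Dani and Margulis \cite{DM}. In \cite{LMW,LMY}, the small positive dimension supplied by a closing lemma is then increased by projection theorems. We replace that step by a dichotomy. If the orbit branches at the scale matching the time that remains, the Cauchy--Schwarz inequality removes one factor. If it does not, a bound for the mass of small sets survives at a coarser scale. The second alternative cannot occur too often, as there are few sets at a coarse scale.

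\section{Main term and bounds for matrix coefficients}\label{sec-main}

We normalise the absolute value of $k$ by $|\pi|=q^{-1}$, and we note that $q\ge9$. Since $FR_x$ is ramified at infinity, the length is multiplicative and satisfies the triangle inequality. Also, $\|\tr\alpha\|\le2\|\alpha\|$, and non-zero elements of $R_x$ have length at least 1.

\begin{lemma}\label{size}
Let $Z=\Z$, and let $R$ be an Eichler order of reduced discriminant $M$. Then $g\mapsto[g]$ is a bijection $X/U_0\to\Cl(R)$ carrying $\vol$ to $\omega$, and $X$ has size at most $M$.
\end{lemma}

\begin{proof}
We refer to \cite{Vo} for the facts used here. The reduced norm maps $B^\times$ onto $\Q_{>0}$ and $\widehat R^\times$ onto $\widehat\Z^\times$. Hence every class has a representative of norm 1, and surjectivity follows from strong approximation. Injectivity follows from $\Q_{>0}\cap\widehat\Z^\times=\{1\}$. The volume of $xU_0$ is proportional to $1/\#R_x^\times$, and $\#R_x^\times$ divides 24. Eichler's mass formula gives $\sum_{x\in X/U_0}1/\#R_x^\times\le M^2/24$, so $\vol(xU_0)\ge M^{-2}$. Finally, the Euclidean lattice $R_x$ has covolume $M/4$. By Minkowski's second theorem, the product of its successive minima is at most $M$, and each of them is at least 1.
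\end{proof}

As $[U_0:U_m]\le q^{3m}$, any $X$ of size at most $M$ satisfies
\begin{equation}\label{cell}
\vol(xU_m)\ge M^{-2}q^{-3m}.
\end{equation}

Matrices act on $\PP^1(k)$ by M\"obius transformations. Thus $g_{a,n}$ is the map $z\mapsto a+\pi^nz$, and $g_{a,n}g_{b,m}=g_{a+\pi^nb,\,n+m}$. Fix $t\ge1$ with $q^t>2M$, and put
\[
J=u(\oo)U_t .
\]
This compact open subgroup acts on $\oo$ by isometries, which preserve the Haar measure. For $h\in J$ and $a\in\oo$, the matrix $u(-h(a))hu(a)$ lies in $J$ and fixes $0$. It is therefore a lower triangular element of $U_t$, and it stays in $U_t$ under $g\mapsto d^{-n}gd^n$ for $n\ge0$. Hence
\begin{equation}\label{commute}
h\,g_{a,n}\in g_{h(a),n}U_t\qquad(h\in J,\ a\in\oo,\ n\ge0).
\end{equation}

\begin{lemma}\label{sublevel}
Let $h\in\PGL_2(k)$ have level $m$, where $1\le m<\infty$. For $y>0$, the set of $a\in\oo$ with $|h(a)-a|\le yq^{-m-1}$ has measure at most $2y^{1/2}$. Moreover,
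\[
\int_\oo|h(a)-a|^{-1/4}\,da\le3q^{(m+1)/4}.
\]
\end{lemma}

\begin{proof}
Represent $h$ by $1+\pi^m(w_{ij})$, where $(w_{ij})\in M_2(\oo)$ is not scalar modulo $\pi$. Then
\begin{equation}\label{drift}
h(a)-a=\frac{\pi^mP(a)}{1+\pi^m(w_{21}a+w_{22})},\qquad P(a)=w_{12}+(w_{11}-w_{22})a-w_{21}a^2 .
\end{equation}
Some coefficient of $P$ has absolute value greater than $q^{-1}$. By Gauss's lemma, $|P(a)|\ge q^{-1}\prod_\theta|a-\theta|$ for $a\in\oo$, where $\theta$ runs over the roots of $P$ with $|\theta|\le1$. We may assume $y<1$. Then every $a$ in the set is within $y^{1/2}$ of one of these at most two roots, which proves the first claim. The second follows from $1+2\int_1^\infty z^{-2}\,dz=3$.
\end{proof}

Since $p$ is odd, the level of $h\in U_1$ is simply the largest $m$ with $h\in U_m$.

The representation of $G$ on the functions of mean zero in $L^2(X)$ is tempered. This is the standard consequence of strong approximation, the Jacquet--Langlands correspondence, and the Ramanujan bounds of Deligne and Drinfeld that is used to construct Ramanujan graphs \cite{Lu,Mo}. By \cite{CHH}, unit $U_0$-finite vectors $v,w$ in a tempered representation satisfy
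\[
|\langle gv,w\rangle|\le(\dim\langle U_0v\rangle\dim\langle U_0w\rangle)^{1/2}\,\Xi(g).
\]
For $g\in U_0d^nU_0$ we have $\Xi(g)\le(2n+1)p^{-n}\le2q^{-n/4}$. Also, $u(b)\in U_0d^jU_0$ if $|b|=p^j\ge1$. We record the outcome.

\begin{proposition}\label{decay}
Let $\phi,\psi$ be $U_t$-invariant functions on $X$, with $\int_X\phi=0$. For $n\ge0$ and $b\in k^\times$,
\[
\left|\int_X\phi(xd^n)\overline{\psi(x)}\,dx\right|\le2q^{3t-n/4}\|\phi\|_2\|\psi\|_2,\qquad
\left|\int_X\phi(xu(b))\overline{\phi(x)}\,dx\right|\le2q^{3t}|b|^{-1/4}\|\phi\|_2^2 .
\]
\end{proposition}

This settles Theorem \ref{main-thm} for $r=1$. Indeed, by \eqref{commute}, $\int_\oo\phi(x_1g_{a,n})\,da$ is the average of $\phi(xd^n)$ over $x\in x_1J$. Take $\psi=\mathbf{1}_{x_1J}/\vol(x_1J)$ and subtract from $\phi$ its mean. By \eqref{cell},
\begin{equation}\label{base}
|\mathcal{E}_n|\le2Mq^{9t/2-n/4}\le q^{-t}\qquad(r=1,\ n\ge26t).
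\end{equation}

\section{The Cauchy--Schwarz trick}\label{sec-CS}

From now on $r\ge2$, and $G$ acts diagonally on $X_1\times\dots\times X_r$. For $m\ge t$, let $H_m$ be the subgroup of $G^r$ generated by $U_m^r$ and the diagonal copy of $J$, which normalises $U_m^r$. We call the orbits of $H_m$ the \emph{tubes of level $m$}. A point $\by$ is \emph{$\tau$-generic} if $\lambda_\tau(\by)\le4\tau$.

If $h$ is a link from $x$ to $x'$, then $g^{-1}hg$ is a link of the same height from $xg$ to $x'g$. Conjugation by $U_0$ preserves levels, and conjugation by $d$ changes them by at most 1. Therefore
\begin{equation}\label{lipschitz}
\lambda_\tau(\by g_{a,n})\le\lambda_\tau(\by)+n\qquad(a\in\oo).
\end{equation}

Let $\phi_1,\dots,\phi_r$ be $U_t$-invariant, with $|\phi_i|\le1$, and put
\[
C_N(\by)=\int_\oo\prod_{i=1}^r\phi_i(y_ig_{a,N})\,da .
\]
By \eqref{commute}, we have $C_N(\by h)=C_N(\by)$ for $h\in J$.

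\begin{proposition}\label{CS}
Assume that Theorem \ref{main-thm} holds for $r-1$ factors, with constant $A'$, and that every $\phi_i$ has mean zero. Let $s\ge t$ and $N\ge36A's$ be integers. Let $\nu$ be a positive measure of total mass at most $c$, supported on finitely many $7A's$-generic points of one tube of level $N-3s$. If every tube of level $N-s$ has $\nu$-mass at most $f$, then
\[
\int|C_N|\,d\nu\le\left(cf+c^2q^{4t-s/4}\right)^{1/2}.
\]
\end{proposition}

\begin{proof}
Fix $\by$ in the support of $\nu$. Any point $v$ of the support can be written as
\[
v=(y_1,\,y_2\delta_{v,2},\,\dots,\,y_r\delta_{v,r})\,h_v,\qquad \delta_{v,i}\in U_{N-3s},\quad h_v\in J.
\]
Put $b_{v,i}(a)=\pi^{-N}(\delta_{v,i}(a)-a)$, so that $g_{\delta_{v,i}(a),N}=g_{a,N}u(b_{v,i}(a))$. By \eqref{commute},
\[
C_N(v)=\int_\oo\phi_1(y_1g_{a,N})F_v(a)\,da,\qquad F_v(a)=\prod_{i=2}^r\phi_i\big(y_ig_{a,N}u(b_{v,i}(a))\big).
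\]
The factor $\phi_1(y_1g_{a,N})$ does not depend on $v$. We write $|C_N(v)|=\epsilon_vC_N(v)$ with $|\epsilon_v|=1$, sum over $v$, and apply the Cauchy--Schwarz inequality in $a$. This gives
\begin{equation}\label{square}
\left(\int|C_N|\,d\nu\right)^2\le\sum_{v,v'}\nu(v)\nu(v')|I_{v,v'}|,\qquad I_{v,v'}=\int_\oo F_v(a)\overline{F_{v'}(a)}\,da .
\end{equation}
Pairs lying in the same tube of level $N-s$ contribute at most $cf$.

Consider any other pair. By \eqref{drift}, $\pi^{3s}b_{v,i}$ is a 1-Lipschitz map from $\oo$ to $\oo$. As $s\ge t$, the functions $b_{v,i}$ and $b_{v',i}$ are constant modulo $\pi^t$ on each disc $a_0+\pi^{4s}\oo$. On this disc, with $a=a_0+\pi^{4s}a'$, we thus have
\[
F_v(a)\overline{F_{v'}(a)}=\prod_{i=2}^r\psi_i\big(y_ig_{a_0,4s}\,g_{a',N-4s}\big),\qquad
\psi_i(x)=\phi_i\big(xu(b_{v,i}(a_0))\big)\overline{\phi_i\big(xu(b_{v',i}(a_0))\big)} .
\]
For $|b|\le q^{3s}$ we have $u(-b)U_{7s}u(b)\subset U_s$, so $\psi_i$ is $U_{7s}$-invariant. By genericity and \eqref{lipschitz},
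\[
7A's+\lambda_{7A's}(\by g_{a_0,4s})\le35A's+4s\le N-4s .
\]
Theorem \ref{main-thm} for $r-1$ factors, with $7s$ in place of $t$, now applies on each disc. Summing over the discs, we find
\begin{equation}\label{I-bound}
|I_{v,v'}|\le q^{-7s}+\int_\oo\prod_{i=2}^r\left|\int_{X_i}\phi_i\big(xu(b_{v,i}(a)-b_{v',i}(a))\big)\overline{\phi_i(x)}\,dx\right|da .
\end{equation}

Since $v$ and $v'$ lie in different tubes of level $N-s$, there is an $i$ for which $h=\delta_{v',i}^{-1}\delta_{v,i}$ has level at most $N-s-1$. For this $i$, we have $|b_{v,i}(a)-b_{v',i}(a)|=q^N|h(a)-a|$. We bound the $i$-th factor of \eqref{I-bound} by Proposition \ref{decay}, and the others by 1. Lemma \ref{sublevel} then yields
\[
|I_{v,v'}|\le q^{-7s}+6q^{3t-s/4}\le q^{4t-s/4}.
\]
Inserting this in \eqref{square} proves the proposition.
\end{proof}

\section{Bounds for links and for the mass of a tube}\label{sec-mass}

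\subsection{Separation and closing}

The arithmetic of the lattices enters the rest of the proof of Theorem \ref{main-thm} through the next two lemmata.

\begin{lemma}\label{separate}
If $\tau\ge t$, there is at most one link from $x$ to $x'$ of height at most $q^\tau$ and level at least $3\tau$.
\end{lemma}

\begin{proof}
Let $h,h'$ be two such links, with multipliers $e,e'$, and let $\alpha\in R_x$ have length at most $M$. Then $ee'(h\alpha h^{-1}-h'\alpha h'^{-1})$ lies in $R_{x'}[1/\varpi]\cap\pi^{3\tau}M_2(\oo)=\pi^{3\tau}R_{x'}$. Its length is at most $2Mq^{2\tau}<q^{3\tau}$, so it vanishes. As such elements $\alpha$ span $M_2(k)$, we get $h=h'$.
\end{proof}

\begin{lemma}\label{closing}
Let $L\ge2$, $m>10L$ and $m\ge t$. Suppose that $\by g_{a,L}$ lies in one tube of level $m$ for more than $(4L+1)q$ classes $a\in\oo/\pi^L\oo$. Then $\lambda_{10L}(\by)\ge m-10L$.
\end{lemma}

\begin{proof}
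Fix representatives of these classes, and let $a_0$ be one of them. For each representative $a$ there are $\delta_a,\delta'_a\in J$, congruent modulo $\pi^m$, such that
\[
y_1g_{a,L}=y_1g_{a_0,L}\delta_a\qquad\text{and}\qquad y_2g_{a,L}=y_2g_{a_0,L}\delta'_a .
\]
The matrices $\varpi^Lg_{a,L}^{\pm1}$ are integral. Hence
\[
\beta_a=\pi^Lg_{a_0,L}\delta_ag_{a,L}^{-1}\in R_{y_1}\qquad\text{and}\qquad\beta'_a=\pi^Lg_{a_0,L}\delta'_ag_{a,L}^{-1}\in R_{y_2}
\]
have determinant $\pi^{2L}$ and length $q^L$, and they are congruent modulo $\pi^m$. The $\beta_a$ are distinct, because $\beta_a^{-1}$ maps $a_0+\pi^L\oo$ onto $a+\pi^L\oo$.

Suppose that they all commute. Then they are integers of norm $\varpi^{4L}$ in a quadratic extension of $F$ with one place at infinity. This extension has at most $4L+1$ ideals of that norm. It has at most $6$ units of norm 1 if $Z=\Z$, and at most $\#\F+1$ otherwise. Both numbers are at most $q$, a contradiction.

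So two of them, say $\beta$ and $\gamma$, do not commute. Let $\beta',\gamma'$ be their partners. The elements $1,\beta,\gamma,\beta\gamma$ form a basis $\alpha_1,\dots,\alpha_4$ of the division algebra $FR_{y_1}$. Its multiplication table is determined by $\det\beta$, $\det\gamma$ and the traces of $\beta,\gamma,\beta\gamma$. These traces differ from those of $\beta',\gamma',\beta'\gamma'$ by elements of $\pi^mZ$ of absolute value at most $4q^{2L}<q^m$, and so they are equal to them. Therefore $\beta\mapsto\beta'$, $\gamma\mapsto\gamma'$ defines an isomorphism $FR_{y_1}\to FR_{y_2}$. Its extension to $M_2(k)$ is conjugation by some $h\in\PGL_2(k)$.

Let $e=\det(\tr\alpha_i\alpha_j)\in Z$. Then $0<\|e\|\le24\cdot2^4q^{8L}\le q^{10L}$, and $eR_{y_1}\subset\sum Z\alpha_i$ by Cramer's rule. Thus $h$ is a link of height at most $q^{10L}$. Since $|e|\ge\|e\|^{-1}$ and $R_{y_1}$ spans $M_2(\oo)$ over $\oo$, we also have $h\alpha h^{-1}\equiv\alpha$ modulo $\pi^{m-10L}$ for all $\alpha\in M_2(\oo)$. Hence $h$ is represented by an element of $\GL_2(\oo)$ that is scalar modulo $\pi^{m-10L}$.
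\end{proof}

\subsection{Estimating the mass of a tube}

Fix a set of representatives of $\oo/\pi\oo$. Let $a=\sum_{i\ge0}a_i\pi^i$ be a random element of $\oo$, so that the digits $a_i$ are independent and uniform. We put
\[
\bx_T=\bx\,g_{a_0,1}\cdots g_{a_{T-1},1},\qquad a^{(T)}=\sum_{i\ge0}a_{T+i}\pi^i .
\]
Then $a^{(T)}$ is uniform in $\oo$ and independent of $a_0,\dots,a_{T-1}$, and $\bx g_{a,n}=\bx_Tg_{a^{(T)},n-T}$. Let $\mu_T$ be the law of $\bx_T$. We shall study the random variable
\[
w(T,m)=\mu_T(\bx_TH_m),
\]
the mass of the tube of level $m$ that contains $\bx_T$.

\begin{lemma}\label{avoid}
If $\tau\ge t$ and $T\ge\lambda_\tau(\bx)$, then $\PP(\bx_T\text{ is not $\tau$-generic})\le2r^2q^{-\tau/2}$.
\end{lemma}

\begin{proof}
Fix a pair $i<j$. Suppose that at time $T$ it has a link of height at most $q^\tau$ and level at least $4\tau+1$. By conjugation, this gives a link at each earlier time. Let $T_1\le T$ be the first time from which its level stays at least $3\tau$ up to time $T$. Let $h$ be the link at time $T_1$, and let $m$ be its level. If $T_1\ge1$, then $m=3\tau$. If $T_1=0$, then $m\le\lambda_\tau(\bx)\le T$.

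By Lemma \ref{separate}, the point $\bx_{T_1}$ leaves at most one possibility for $h$. Write $a'=a^{(T_1)}$ and $g=g_{a',T-T_1}$. Since $g^{-1}hg$ has level at least $4\tau+1$, we have
\[
|h(a')-a'|=q^{-(T-T_1)}|g^{-1}hg(0)|\le q^{-(T-T_1)-4\tau-1}.
\]
For a fixed value of $T_1$, and given $\bx_{T_1}$, Lemma \ref{sublevel} bounds the probability of this inequality by $2q^{(m-4\tau-T+T_1)/2}$. Summing over $T_1$, we obtain at most
\[
2q^{-2\tau}+2q^{-\tau/2}\sum_{l\ge0}q^{-l/2}\le4q^{-\tau/2}.
\]
It remains to sum over the pairs $i<j$.
\end{proof}

\begin{lemma}\label{initial}
Let $L\ge\max\{6,t\}$, $m>50L$ and $T\ge L+\lambda_{10L}(\bx)$. Then
\[
\PP\big(w(T,m)>q^{-L/2}\big)\le4r^2q^{-5L}.
\]
\end{lemma}

\begin{proof}
Write $\mu_T=\mu'+\mu''$, where $\mu'$ comes from the event that $\bx_{T-L}$ is $10L$-generic. By Lemma \ref{avoid}, the total mass of $\mu''$ is at most $2r^2q^{-5L}$. As $m-10L>40L$, Lemma \ref{closing} shows that every tube of level $m$ has $\mu'$-mass at most $(4L+1)q^{1-L}\le\frac12q^{-L/2}$. So a tube of $\mu_T$-mass greater than $q^{-L/2}$ receives at least half of that mass from $\mu''$.
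\end{proof}

The last lemma of this section shows that the mass of a tube hardly increases with time, provided that the level is adjusted.

\begin{lemma}\label{propagate}
If $s\ge1$ and $m\ge\max\{s,t\}$, then $\EE\big[w(T+s,m+s)/w(T,m)\big]\le3$.
\end{lemma}

\begin{proof}
By \eqref{commute}, $Jd^sJ$ is the union of the $q^s$ cosets $g_{b,s}J$. As $G$ is unimodular, $Jd^{-s}J$ is also a union of $q^s$ cosets, say $h_lJ$. Fix a tube $\mathcal{D}=\bz H_{m+s}$, and suppose that $\by g_{b,s}\in\mathcal{D}$. Write $\by g_{b,s}=\bz\mathbf{u}h$ with $\mathbf{u}\in U_{m+s}^r$ and $h\in J$, and write $hg_{b,s}^{-1}=h_lh'$ with $h'\in J$. Then
\[
\by=\bz h_l\,\mathbf{u}'h',\qquad \mathbf{u}'=h_l^{-1}\mathbf{u}h_l\in U_m^r .
\]
In particular, $\by$ and $\bz h_l$ lie in the same tube of level $m$.

We claim that $\by$ and $l$ leave at most three possibilities for $b$ modulo $\pi^s$. The element $h''=u'_1h'\in J$ satisfies $y_1=z_1h_lh''$, so it is determined up to the stabiliser of $z_1h_l$ in $J$. This stabiliser is a finite group of units of a definite order, and its cardinality is a power of the residue characteristic. If $Z=\Z$, the cardinality also divides 24, and so it is at most 3. If $Z=\F[T]$, it is 1, because a division algebra has no non-trivial unipotent elements. Moreover, $h_l^{-1}(\oo)$ is a disc of radius $q^{-s}$ in $\oo$, and is therefore preserved by $u_1'\in U_s$. Thus
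\[
b+\pi^s\oo=g_{b,s}(\oo)=h'^{-1}h_l^{-1}(\oo)=h''^{-1}h_l^{-1}(\oo),
\]
which proves the claim.

Let $\mathcal{C}$ run over the tubes of level $m$ with $\mu_T(\mathcal{C})>0$. By the claim,
\[
\sum_{\mathcal{C}}\PP(\bx_{T+s}\in\mathcal{D}\mid\bx_T\in\mathcal{C})\le\sum_{\mathcal{C}}3q^{-s}\,\#\{l\mid\bz h_l\in\mathcal{C}\}\le3 .
\]
Multiplying the left side by $\mu_{T+s}(\mathcal{D})$ and summing over $\mathcal{D}$ gives the required expectation.
\end{proof}

\section{Final estimates}\label{final}

\begin{proof}[Proof of Theorem \ref{main-thm}]
The case $r=1$ is \eqref{base}. Let $r\ge2$, assume the theorem for fewer factors, and let $A'$ be the constant for $r-1$ factors. We first treat the case in which every $\phi_i$ has mean zero. Put
\[
V=22000\,rA',\qquad \eta=2t\big(1+\lceil\log(10r^2V)\rceil\big),\qquad s=400\eta,\qquad L=8V\eta,\qquad A^*=409V\eta/t.
\]
We shall show that $|\mathcal{E}_n|\le q^{-t}$ as soon as $n\ge A^*t+\lambda_{A^*t}(\bx)$. For $0\le j\le V$, we set
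\[
N_j=(36A'+V-j)s,\qquad T_j=n-N_j,\qquad f_j=w(T_j,N_j-s),\qquad c_j=w(T_j,N_j-3s).
\]
Since $N_0\le401V\eta$, we have $T_j\ge L+\lambda_{A^*t}(\bx)$. Both $10L$ and $7A's$ are at most $A^*t$, so Lemmata \ref{avoid} and \ref{initial} apply at these times.

For $0\le j<V$, let $E_j$ be the event that $\bx_{T_j}$ is $7A's$-generic and $f_j\le q^{-\eta}c_j$. It depends only on $\bx_{T_j}$. Restrict $\mu_{T_j}$ to this event and to a tube of level $N_j-3s$ whose full mass is $c$. Proposition \ref{CS} applies to the restriction with $f=q^{-\eta}c$. Summing over the tubes, we obtain
\[
\EE\big[\mathbf{1}_{E_j}|C_{N_j}(\bx_{T_j})|\big]\le\big(q^{-\eta}+q^{4t-100\eta}\big)^{1/2}\le2q^{-\eta/2}.
\]
The conditional expectation of $\prod_i\phi_i(x_ig_{a,n})$, given the first $T_j$ digits of $a$, is $C_{N_j}(\bx_{T_j})$. Splitting according to the first $j$ for which $E_j$ occurs, we get
\begin{equation}\label{stop}
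|\mathcal{E}_n|\le2Vq^{-\eta/2}+\PP(\text{no $E_j$ occurs}).
\end{equation}

Suppose that no $E_j$ occurs. Then at least one of the following holds.

(1) Some $\bx_{T_j}$ with $j<V$ is not $7A's$-generic. By Lemma \ref{avoid}, this has probability at most $2r^2Vq^{-\eta}$.

(2) We have $f_{j+1}>q^\eta c_j$ for some $j<V$. Note that $f_{j+1}=w(T_j+s,N_j-2s)$. By Lemma \ref{propagate} and Markov's inequality, this has probability at most $3Vq^{-\eta}$.

(3) We have $f_0>q^{-4V\eta}$. Since $N_0-s>Vs=50L$, Lemma \ref{initial} bounds the probability by $4r^2q^{-\eta}$.

(4) We have $f_V\le q^{-2V\eta}$. Indeed, if (1) and (2) fail, then $f_{j+1}\le q^\eta c_j\le q^{2\eta}f_j$ for all $j<V$, and we are in this case unless (3) holds. By \eqref{cell}, the number of tubes of level $N_V-s$ is at most
\[
\big(M^2q^{108A's}\big)^r\le q^{43600\,rA'\eta}\le q^{2V\eta-\eta}.
\]
So this case has probability at most $q^{-\eta}$.

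Adding these bounds in \eqref{stop}, we find $|\mathcal{E}_n|\le10r^2Vq^{-\eta/2}\le q^{-t}$, as claimed.

For general $\phi_i$, write $\phi_i=\int\phi_i+2\phi_i^0$, where $\phi_i^0$ has mean zero and $|\phi_i^0|\le1$, and expand the product in \eqref{def-E}. To each non-constant term we apply either the case just proved or the induction hypothesis, with $(r+1)t$ in place of $t$. The total error is at most $3^rq^{-(r+1)t}\le q^{-t}$. Hence the theorem holds with the constant $(r+1)A^*$, and so with any larger one.

Finally, $A'\le(100r)^{5r-5}$ gives $1+\lceil\log(10r^2V)\rceil\le5r\log(100r)\le15r^2$. Therefore
\[
(r+1)A^*\le\tfrac32r\cdot818\cdot22000\,rA'\cdot15r^2\le(100r)^5A'\le(100r)^{5r}. \qedhere
\]
\end{proof}

We turn to the setting of Theorem \ref{thm-mix}. For $y\in\widehat B^\times$, put
\[
R(y)=y_p^{-1}\big(B\cap y\widehat Ry^{-1}\big)y_p\subset M_2(\Z_p).
\]
This is a definite Eichler order with the same discriminant as $R$, and it contains $\OO_K$ if $y\in\widehat K^\times$. The next lemma converts a link into an ideal of small norm.

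\begin{lemma}\label{ideal}
Let $y,y'\in\widehat K^\times$. Suppose that $ehR(y)h^{-1}\subset R(y')[1/p]$, where $e$ is an integer with $1\le e\le Q$ and $h\equiv1$ modulo $p^\nu$. Put $Y=4QM^2|D|$. If $Y^2<p^\nu\le p^n$, then the class $\tau$ of $y/y'$ in $\Pic(\OO_n)$ satisfies
\[
\mathrm{N}(\tau)\le p^{2(n-\nu)}Y^3|D| .
\]
\end{lemma}

\begin{proof}
Take $\alpha\in R(y)\setminus K$ of length at most $M$, and let $\alpha'=eh\alpha h^{-1}\in R(y')$. The elements
\[
\xi=\alpha\sqrt D-\sqrt D\alpha\ne0,\qquad \xi'=\alpha'\sqrt D-\sqrt D\alpha'
\]
anticommute with $\sqrt D$, and $\xi'\equiv e\xi$ modulo $p^\nu$. Hence $\xi'\xi\equiv c$ modulo $p^\nu$, where $c=e\xi^2$ is an integer with $0<|c|\le Y$. (In this proof $|c|$ is the real absolute value.)

Write $\xi=y_p^{-1}\beta y_p$ and $\xi'=y_p'^{-1}\beta'y_p'$ with $\beta,\beta'\in B$. These also anticommute with $\sqrt D$, so $\gamma=\beta'\beta\in K$. The integers $\gamma\bar\gamma=\det(\xi'\xi)$ and $c^2$ lie in $[0,Y^2]$ and are congruent modulo $p^\nu$, so they are equal. By Hilbert's Theorem 90, $\gamma=c\kappa/\bar\kappa$ for some $\kappa\in K^\times$.

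Multiply $\kappa y/y'$ by an element of $\widehat\Q^\times$ so that every component becomes a primitive integer of $K\otimes\Q_\ell$, and call the result $z$. It represents $\tau$, and
\[
cz/\bar z=(y'^{-1}\beta'y')(y^{-1}\beta y)\in\widehat R\cap\widehat K=\widehat\OO_K .
\]
At a split prime, this shows that the norm of $z_\ell$ divides $c$. At an inert prime $z_\ell$ is a unit, and at a ramified prime its norm divides $D$. So the ideal of $z$ has norm at most $|cD|$.

At $p$, we have $cz_p/\bar z_p=\xi'\xi\equiv c$, and so $cz_p\equiv c\bar z_p$ modulo $p^\nu$. Hence $cz_p\in\Z_p+p^\nu\sqrt D\,\Z_p$. Therefore $p^{n-\nu}cz$ lies in $\widehat\OO_n$. It defines an integral ideal in the class $\tau$, of norm at most $p^{2(n-\nu)}|c^3D|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-mix}]
Let $t$ be the largest integer with $q^{8At}\le\mathcal{N}$. The asserted bound is at least $2M|D|q^{-t}$. So we may assume that $q^t>2M|D|$, and it suffices to prove the bound $q^{-t}$. Note that $n\ge16At$. Write $n=n_0+2n'$ with $n_0\in\{1,2\}$, and put $\epsilon=\diag(p^{n_0},1)$.

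For $a\in\Z_p$, let $\gamma_a=1+p^{n_0}a\sqrt D\in(K\otimes\Q_p)^\times$. This is $u(p^{n_0}a)$ times a lower triangular element of $\GL_2(\Z_p)$, and hence
\[
\gamma_a\diag(p^n,1)\in\epsilon\,g_{a,n'}\,\Q_p^\times\GL_2(\Z_p).
\]
The average over $\sigma$ is unchanged if we replace $\sigma$ by $\sigma\gamma_a$ and also average over $a$. We therefore fix $\sigma$ and choose id\`eles $y_i$ representing $\sigma\tau_i$. Then $z_{R_i}(\sigma\gamma_a\tau_i)=[y_i\epsilon g_{a,n'}]$.

Let $X_i$ be the space attached to $R_i(y_i\epsilon)$, and let $x_i$ be its identity coset. Define $\phi_i(x_ig)$ to be 1 if $[y_i\epsilon g]=c_i$, and 0 otherwise. By Lemma \ref{size}, $X_i$ has size at most $M$ and $\int\phi_i=\omega(c_i)$. Thus Theorem \ref{main-thm} gives the result, provided that $\lambda_{At}(\bx)\le n'-At$.

If this fails, there is a link $h$ from some $x_i$ to some $x_j$, of height at most $Q=q^{At}$ and level at least $n'-At+1$. The two algebras are then isomorphic, so $R_i=R_j$. The element $\epsilon h\epsilon^{-1}$ has a representative congruent to 1 modulo $p^\nu$, where $\nu=n-2At-2$. We have $Y\le q^{(A+2)t}$ and $p^\nu\ge q^{7At-1}>Y^2$. Lemma \ref{ideal} now yields
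\[
\mathrm{N}(\tau_i\tau_j^{-1})\le q^{2At+2}\,q^{3(A+2)t}\,q^t<q^{8At}\le\mathcal{N},
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-CV}]
For $\ell\in S$, the endomorphism ring $R_\ell$ of $\red_\ell(P_0)$ is an Eichler order of discriminant $N\ell$ containing $\OO_K$, in the algebra ramified at $\ell$ and $\infty$. By means of Tate modules, the supersingular points of $X_0(N)$ are identified with $\Cl(R_\ell)$. This identification preserves $\omega$ and, with a suitable normalisation of the Artin map, sends $\red_\ell(P_n^\sigma)$ to $z_{R_\ell}(\sigma)$; see \cite[Proposition 3.3]{Ri} and \cite{Co,CV}. By Theorem \ref{thm-mix}, it remains to show that $\mathrm{N}(\tau)\ge p^{n/m}$ whenever $\tau\in\Delta\setminus\Delta_0$ and $\tau^m=1$.

Suppose that the image of $\tau$ in $\Pic(\OO_n)$ contains an integral ideal $\mathfrak a$ of smaller norm, and let $z\in\widehat\OO_n$ be an id\`ele generating $\mathfrak a$. Then $\mathfrak a^m$ is generated by an element of $\OO_n$ of norm less than $p^n$, which must lie in $\Z$. Hence $z\widehat\OO_K=\bar z\widehat\OO_K$. It follows that the part of $z$ away from $p$ has its class in $\Delta_0$, and that $z_p$ is $p^j$ times a unit, where $p^{2j}<p^n$. Since $z_p\in\OO_n\otimes\Z_p$ and $j<n$, this unit lies in $\OO_1\otimes\Z_p$.

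Thus $\tau\in\Delta_0W$, where $W$ is the kernel of $\mathcal{G}\to\Pic(\OO_1)$. As $\OO_1^\times=\{\pm1\}$, we have $W\cong(\OO_1\otimes\Z_p)^\times/\Z_p^\times\cong\Z_p$, which has no torsion. So $\tau\in\Delta_0$, a contradiction.
\end{proof}

\end{document}
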